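\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\N}{N}
\newcommand\FF{\mathbb F}
\newcommand\bW{\mathbb W}
\newcommand\bZ{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\mm{\mathsf m}
\newcommand\hh{\mathsf h}
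\newcommand\be{\mathbf e}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

\begin{document}

\title[Loop Deligne--Lusztig varieties for arbitrary isocrystals]{On loop Deligne--Lusztig varieties of Coxeter type\\ for arbitrary isocrystals and characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the multiplicities in every homology group of the loop Deligne--Lusztig variety of Coxeter type for $\GL_n$, in terms of the local Langlands and Jacquet--Langlands correspondences. There is no condition on the isocrystal, on the character of the torus, or on the residue characteristic. Characters with non-trivial Galois stabilizer give the discrete series whose parameters have non-trivial monodromy. For characters in general position the homology vanishes at every non-basic isocrystal, as conjectured by Chan and Ivanov. We also prove this vanishing for Coxeter elements of all unramified reductive groups.
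\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a non-archimedean local field of residue characteristic $p$. Let $\breve K$ be the completion of its maximal unramified extension, with Frobenius $\sigma$, and let $L\subseteq\breve K$ be the extension of degree $n$. For $b\in\GL_n(\breve K)$, a construction going back to Lusztig \cite{Lus79} gives the loop Deligne--Lusztig variety of Coxeter type $X(b)$. It carries commuting actions of $L^\times$ and of the automorphism group $G_b$ of the isocrystal $(\breve K^n,b\sigma)$. Each smooth character $\theta$ of $L^\times$ therefore cuts out smooth $G_b$-representations $H_i(X(b))_\theta$ in its $\ell$-adic homology. The group $G_b$ is a product of inner forms of general linear groups, one for each slope. One calls $b$ \emph{basic} if there is only one slope.

Chan and Ivanov \cite[Theorem A]{CI23} proved that $R_T^G(\theta)=\sum_i(-1)^iH_i(X(b))_\theta$ realizes the local Langlands and Jacquet--Langlands correspondences under three hypotheses: $b$ is basic, $\theta|_{U_L^1}$ has trivial stabilizer in $\Gal(L/K)$, and $p>n$. They interpreted this as a computation of the basic stalks of a sheaf on the stack of isocrystals, and conjectured that its other stalks vanish \cite[Conjecture 9.3]{CI23}. In this article we remove all three hypotheses, and we treat each homology group separately.

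The statement uses the following notation.
\begin{itemize}
\item $\sigma_\theta=\Ind_{\mathcal W_L}^{\mathcal W_K}(\theta\mu)$, where $\mu$ is the unramified character sending a uniformizer to $(-1)^{n-1}$. Its restriction to inertia is $\cI_\theta=\bigoplus_{\gamma\in\Gal(L/K)}\theta^\gamma|_{U_L}$.
\item $d$ is the number of distinct conjugates $\theta^\gamma$. We say that $\theta$ is \emph{in general position} if $d=n$. In that case, and for basic $b$, we put $\pi_\theta={\rm JL}({\rm LL}(\sigma_\theta))$.
\item $\sw(\theta)=\sum_\gamma r_\gamma$, where $r_\gamma\ge0$ is the least integer such that $\theta^\gamma=\theta$ on $U_L^{r_\gamma+1}$. Thus $n\sw(\theta)$ is the Swan conductor of $\sigma_\theta\otimes\sigma_\theta^\vee$.
\item A \emph{discrete series} is an irreducible essentially square-integrable representation. If $\tau$ is a discrete series of an inner form of $\GL_m(K)$, then $\cI(\tau)$ is the restriction to inertia of the Weil--Deligne representation ${\rm LL}^{-1}{\rm JL}^{-1}(\tau)$, with the monodromy operator forgotten.
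\item $\rk G_b$ is the $K$-rank of $G_b$, which is the number of simple summands of the isocrystal.
\end{itemize}

\begin{thma}
Let $p$, $b$ and $\theta$ be arbitrary. Let $\Pi$ be a representation of $G_b$ parabolically induced from a discrete series $\tau_1\boxtimes\dots\boxtimes\tau_k$ of a Levi subgroup with $k\geq1$ blocks. If $\bigoplus_j\cI(\tau_j)\cong\cI_\theta$ and $K^\times$ acts on $\Pi$ through $\theta$, then
\[
\sum_i\dim\Hom_{G_b}\bigl(H_i(X(b))_\theta,\Pi\bigr)\,x^i=x^{\sw(\theta)+\rk G_b-k}\,(1+x)^{k-1}.
\]
Otherwise the left hand side is zero. Moreover, the groups $H_i(X(b))_\theta$ all vanish if and only if some isoclinic component of the isocrystal has dimension not divisible by $d$.
\end{thma}

The functor $\Hom_{G_b}(H_i(X(b))_\theta,-)$ is exact on representations on which $K^\times$ acts through $\theta$, and the $\Pi$ span the Grothendieck group. So Theorem A determines the multiplicity of every irreducible quotient in every degree. For example, if $b$ is basic, then the discrete series which occur are the $n/d$ representations with parameters $\sigma_{\theta'}\otimes{\rm Sp}(n/d)$. Here $\theta'$ runs through the characters of the subextension of degree $d$ with $\theta'\circ\N=\theta$, and ${\rm Sp}$ is normalized to have trivial determinant. Each of them occurs once, in degree $\sw(\theta)+\rk G_b-1$.

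For $d=n$ we obtain the following, which contains \cite[Conjecture 9.3]{CI23}.

\begin{corb}
Let $\theta$ be in general position. For all $p$ and $b$,
\[
H_i(X(b))_\theta\cong\begin{cases}\pi_\theta&\text{if $b$ is basic and $i=\sw(\theta)+\rk G_b-1$,}\\0&\text{otherwise.}\end{cases}
\]
\end{corb}

The vanishing is not special to $\GL_n$. The terms in the next statement are recalled in Section \ref{sec:general}.

\begin{thmc}
Let $\mathbf G$ be an unramified reductive group over $K$, let $\dot c$ lift a twisted Coxeter element, and let $\theta$ be a non-singular character of the corresponding torus. Then $H_i(\dot X_{\dot c}(b))_\theta=0$ for all $i$ and all non-basic $b\in\mathbf G(\breve K)$.
\end{thmc}

We prove Theorem A in four steps.
\begin{itemize}
\item[(1)] We replace $X(b)$ by the space of all cyclic vectors of the isocrystal, and $\theta$ by a multiplicative local system. The resulting homology is defined for isocrystals of every dimension (Section \ref{sec:cyclic}).
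\item[(2)] We factor the minimal polynomial of a cyclic vector. This shows that the homology is multiplicative, both under the slope decomposition and under parabolic induction (Section \ref{sec:product}).
\item[(3)] For basic $b$ we express each homology group through a classical Deligne--Lusztig variety (Section \ref{sec:depth}). Traces on very regular elements then identify the supercuspidal quotients.
\item[(4)] For any other discrete series, step (2) leaves four possibilities for the polynomial in Theorem A. A sign in the Plancherel formula excludes three of them (Section \ref{sec:realization}).
\end{itemize}

\subsection*{Related work}

\subsubsection*{Basic elements}
For basic $b$ the problem lives on a parahoric subgroup, where much has been proved since \cite{CI23}. The Euler characteristic was compared with Yu's construction by Chan--Oi \cite{CO}, Nie \cite{Nie24} and Liu--Nie \cite{LN}, under various conditions on the residue field; see also \cite{Cha24,Tak}. Liu--Nie--Yu \cite{LNY} prove irreducibility and supercuspidality of the compact induction for all $p$, for characters with trivial stabilizer. We therefore claim no novelty for the basic case of Corollary B at the level of Euler characteristics.

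Ivanov--Nie \cite{IN25} describe the individual cohomology groups, and step (3) is a variant of their result. Their description through a classical variety assumes that a certain twisted Levi subgroup is standard, which usually fails for the Borel subgroup used here, so we give a direct proof. Its first half is their localization argument, and the subgroups that appear are those of Howe \cite{Howe} and Yu \cite{Yu}. The new content of Theorem A lies in the non-basic elements, in the characters with $d<n$, and in the formula covering all cases.

\subsubsection*{Non-basic elements and unipotent quotients}
The spaces for general $\mathbf G$ and $b$ were introduced by Ivanov \cite{Iva23a}, who also worked out the case of $\GL_2$. The description by cyclic vectors comes from \cite{Lus79,CI21}. Our product formulas are modelled on Lusztig's description of unipotent quotients of Coxeter varieties \cite[\S2]{Lus76}; see also \cite{BR}. Proposition \ref{prop:factor}(ii) is a reformulation of the quotient computed in \cite[\S6]{CI23}. Theorem C, but not Theorem A, uses Nie's description of the Newton strata in the Steinberg cross-section \cite{Nie23}.

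\subsubsection*{What is not proved}
The further conjecture of Chan and Ivanov on Hecke eigensheaves is phrased in a sheaf formalism whose existence they assume. We supply the stalk computation it needs but do not construct that formalism; see \S\ref{sec:sheaf}. We do not treat elliptic elements other than Coxeter elements.

\section{Notation}

Let $\FF_q$ be the residue field of $K$, $\varpi$ a uniformizer, and $\val(\varpi)=1$. Let $K_m\subseteq\breve K$ be the extension of degree $m$, and $U_{K_m}\supseteq U_{K_m}^1\supseteq\cdots$ its unit filtration. We fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and we ignore Tate twists.

All schemes are perfect schemes over $\overline\FF_q$. A (smooth) \emph{variety} is the perfection of a (smooth) separated scheme of finite type. For a perfect $\overline\FF_q$-algebra $R$, let $\bW(R)$ be $R[\![\varpi]\!]$ or the ring of ramified Witt vectors, according to the characteristic of $K$. We regard $\cO_{\breve K}$-lattices as group schemes, and $\bW^\times$ is the group scheme of units. The pointwise valuation of $f\in\bW(R)[1/\varpi]$ is upper semicontinuous on ${\rm Spec}\,R$. It is finite and locally constant if and only if $f$ is a unit.

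Let $S$ be a cofiltered limit of varieties $S_j$ along affine maps, and let $\cF$ be a rank one local system coming from some $S_j$. We define $H_i(S,\cF)$ as the dual of $\varinjlim_jH^i(S_j,\cF^\vee)$. This does not depend on the presentation. For a smooth variety of pure dimension it equals $H_c^{2\dim S-i}(S,\cF)$, so it agrees with the homology of \cite{Lus79} and \cite[\S2.7]{IN24}. Besides the K\"unneth formula and proper base change we use the following standard facts.
\begin{itemize}
\item[(H1)] Pulling back to a bundle of affine spaces does not change homology.
\item[(H2)] If $S'\to S$ is a torsor under a profinite group $\Gamma$, then $H_i(S,\cF)=H_i(S',\cF)^\Gamma$.
\item[(H3)] A non-trivial multiplicative local system on a connected commutative group has no cohomology, with or without supports.
\item[(H4)] If $S'\subseteq S$ is a closed immersion of smooth varieties of codimension $c$, and all groups $H_c^j(S\smallsetminus S',\cF)$ vanish, then $H_i(S,\cF)=H_{i-2c}(S',\cF)$.
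\end{itemize}

\section{Coxeter-type loop Deligne--Lusztig schemes and cyclic vectors}\label{sec:cyclic}

\subsection{Cyclic vectors}
Let $(V,\phi)$ be an isocrystal over $\breve K$ of dimension $m\ge1$. Let $\kappa=\deg V$ be the sum of its slopes, and let $G=G(V)$ be its automorphism group. Let $Y(V)$ be the functor of \emph{cyclic vectors}: its $R$-points are the $v\in V\otimes_{\breve K}\bW(R)[1/\varpi]$ such that $v,\phi v,\dots,\phi^{m-1}v$ is a basis. Such a $v$ is killed by a unique twisted polynomial
\[
P_v=\phi^m+a_1\phi^{m-1}+\dots+a_m.
\]
Choose a generator $\omega$ of $\bigwedge^mV$ with $\phi\omega=(-1)^m\varpi^\kappa\omega$, and write $v\wedge\dots\wedge\phi^{m-1}v=\Delta(v)\omega$. Applying $\phi$ gives
\begin{equation}\label{eq:delta}
\delta(v):=\varpi^{-\kappa}a_m=\sigma(\Delta(v))/\Delta(v)\in\bW^\times.
\end{equation}
The function $\delta$ is $G$-invariant, and $\delta(tv)=\sigma^m(t)t^{-1}\delta(v)$ for a scalar $t$. So $G\times K_m^\times$ acts on $X(V):=\delta^{-1}(1)$.

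Let $V=(\breve K^n,b\sigma)$, with standard basis $\be_0,\dots,\be_{n-1}$. Define $\dot w$ by $\dot w\be_i=\be_{i+1}$ for $i<n-1$ and $\dot w\be_{n-1}=-\varpi^\kappa\be_0$. Let $\mathbf U$ be the upper unitriangular group. By definition \cite[\S3.4]{CI23},
\[
X(b)=\{g\in L\!\GL_n/L\mathbf U: g^{-1}b\sigma(g)\in L\mathbf U\,\dot w\,L\mathbf U\}.
\]
Any other lift of the Coxeter element gives an isomorphic or an empty space, by the argument of \cite[Lemma 3.5]{CI23}. The double coset $\mathbf U\dot w\mathbf U$ consists of the $h$ with $h\be_i\in\be_{i+1}+\langle\be_0,\dots,\be_i\rangle$ for $i<n-1$ and $\det h=\det\dot w$. Hence each point of $X(b)$ has a unique representative with columns $v,\phi v,\dots,\phi^{n-1}v$, and $X(b)=X(V)$. This holds whether or not $b$ is basic.

\subsection{The isoclinic case}\label{sec:isoclinic}
Suppose that $V$ has a single slope $\lambda$, with denominator $n_0$. Call a valuation $\|\cdot\|$ on $V$ \emph{adapted} if its finite values lie in $\frac1{n_0}\bZ$ and $\|\phi u\|=\|u\|+\lambda$. It induces adapted valuations on subobjects and quotients, and a valuation on spaces of linear maps. We write $V_{\ge a}$, $V_{>a}$ and $\gr_aV$ for the filtration and its graded pieces. The space $\gr_0V$ has dimension $\rk G$ and carries the Frobenius $\varpi^{-n_0\lambda}\phi^{n_0}$.

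Let $Y_\cO\subseteq V_{\ge0}$ be the preimage of the open set of cyclic vectors of $\gr_0V$. Equivalently, the images of the $\phi^iv$ in $\gr_{i\lambda}V$, for $0\le i<m$, form a basis of $\gr V$ over $\gr\breve K$. Thus for $v\in Y_\cO$ the basis $(\phi^iv)$ is orthogonal, and $\val(a_k)\ge k\lambda$. Let $X_\cO=X(V)\cap Y_\cO$, and let $G_\cO\subseteq G$ be the stabilizer of the valuation. It is a maximal compact subgroup.

By \cite[Proposition 3.6]{CI23} we have scheme-theoretically disjoint decompositions
\begin{equation}\label{eq:dec}
X(V)=\coprod_{g\in G/G_\cO}gX_\cO,\qquad Y(V)=\coprod_{g\in G/G_\cO}gY_\cO.
\end{equation}
The second follows from the first because $X(V)\times\bW^\times\to Y(V)$ is a $U_{K_m}$-torsor. In particular all adapted valuations are conjugate under $G$.

\subsection{The local system of a character}\label{sec:L}
The Lang map $t\mapsto\sigma^n(t)t^{-1}$ of $\bW^\times$ is a $U_L$-torsor, with $u\in U_L$ acting by $t\mapsto u^{-1}t$. Let $\cL$ be the local system attached to $\theta|_{U_L}$. We normalize it so that, for any $f\colon S\to\bW^\times$, the group $H_i(S,f^*\cL)$ is the $\theta$-eigenspace in the homology of the pulled back torsor.

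The local system $\cL$ is multiplicative, and $(\sigma^m)^*\cL\cong\cL$ if and only if $d\mid m$. Write $\theta|_{U_L}=\theta_d\circ\N_{L/K_d}$. If $d\mid m$, then $\cL$ is also the local system attached to the character $\theta_m=\theta_d\circ\N_{K_m/K_d}$ of $U_{K_m}$. We have
\begin{equation}\label{eq:additive}
\sw(\theta_m)=\tfrac md\sw(\theta_d),\qquad \cI_{\theta_m}\cong\cI_{\theta_d}^{\oplus m/d}.
\end{equation}

\section{A product formula}\label{sec:product}

Let $0\to V'\to V\to V''\to0$ be an exact sequence of non-zero isocrystals, of dimensions $m',m,m''$. For $v\in V$ let $\bar v$ be its image in $V''$. If $\bar v$ is cyclic, put $v'=\varpi^{-\deg V''}P_{\bar v}v\in V'$.

\begin{prop}\label{prop:factor}
\begin{itemize}
\item[(i)] If $V'$ is an isoclinic component of $V$, then $v\mapsto(v',\bar v)$ is a $G(V)$-equivariant isomorphism $Y(V)\to Y(V')\times Y(V'')$.
\item[(ii)] Let $V$ be isoclinic, and let $P\subseteq G(V)$ be the stabilizer of $V'$, with unipotent radical $N$. Then $v\mapsto(v',\bar v)$ is a $(P\cap G_\cO)$-equivariant map $Y_\cO(V)\to Y_\cO(V')\times Y_\cO(V'')$, and it is a torsor under $N\cap G_\cO$.
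\end{itemize}
In both cases $\delta(v)=\delta(v')\delta(\bar v)$.
\end{prop}

\begin{proof}
Suppose that $\bar v$ is cyclic. The family $(\phi^iv)_{i<m}$ differs by a unitriangular matrix from
\[
v,\ \phi v,\ \dots,\ \phi^{m''-1}v,\quad P_{\bar v}v,\ \phi P_{\bar v}v,\ \dots,\ \phi^{m'-1}P_{\bar v}v.
\]
So $\Delta(v)$ is a non-zero constant times $\Delta(v')\Delta(\bar v)$, and $v$ is cyclic if and only if $v'$ is. In that case $P_v=P_{v'}P_{\bar v}$, which gives the formula for $\delta$.

(i) Let $\lambda$ be the slope of $V'$, and write $v=v_1+\bar v$ in $V=V'\oplus V''$. Then $P_{\bar v}v=P_{\bar v}v_1$. At a geometric point $\bar v$ of $Y(V'')$, the Newton polygon of $P_{\bar v}=\sum_ka_k\phi^{m''-k}$ is that of $V''$ (see \cite[Lemma 6.1]{CI21}). As $\lambda$ is not one of its slopes, $\val(a_k)-k\lambda$ is minimal for a unique $k$. Both $k$ and $\val(a_k)$ are independent of $\bar v$. For any $R$-point $\bar v$ of $Y(V'')$ it follows that $a_k$ is a unit, and that
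\begin{equation}\label{eq:dominant}
P_{\bar v}=a_k\phi^{m''-k}(1+\epsilon)\quad\text{on }V'\otimes\bW(R)[1/\varpi],
\end{equation}
where $\epsilon$ is additive and raises every adapted valuation by at least a fixed positive amount. So this operator is bijective. This proves (i) for the subfunctor of $Y(V)$ on which $\bar v$ is cyclic.

It remains to show that this subfunctor is all of $Y(V)$. Let $v\in Y(V)(R)$. At each geometric point both $v_1$ and $\bar v$ are cyclic, being images of $v$. Apply \eqref{eq:dominant} with the adapted valuation for which $v_1\in Y_\cO(V')$. It shows that $\Delta(P_{\bar v}v_1)$ and $\Delta(a_k\phi^{m''-k}v_1)$ have the same valuation. Hence pointwise
\[
\val\Delta(v)=\val\Delta(v_1)+\val\Delta(\bar v)+\text{constant}.
\]
The left side is locally constant, and both terms on the right are upper semicontinuous. So both are locally constant, and $\Delta(\bar v)$ is a unit.

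(ii) If $v\in Y_\cO(V)$ then $\bar v\in Y_\cO(V'')$, since a cyclic vector of $\gr_0V$ maps to one of $\gr_0V''$. Conversely let $v\in V_{\ge0}$ lift $\bar v\in Y_\cO(V'')$. Then $v'\in V'_{\ge0}$. The above change of basis, carried out in $\gr V$, shows that $v\in Y_\cO(V)$ if and only if $v'\in Y_\cO(V')$.

Attach to $v$ the linear section $s\colon V''\to V$ with $s(\phi^i\bar v)=\phi^iv$ for $i<m''$. It satisfies $\|s\|\ge0$. The map $\phi s-s\phi$ kills $\phi^i\bar v$ for $i<m''-1$, and it sends $\phi^{m''-1}\bar v$ to $P_{\bar v}v$. Conversely, every section with $\|s\|\ge0$ and this vanishing property comes from $v=s(\bar v)$. So our map is a base change of the Lang map
\[
\{\text{sections }s\text{ with }\|s\|\ge0\}\longrightarrow\Hom(V'',V')_{\ge0},\qquad s\mapsto\phi s\phi^{-1}-s.
\]
The latter is a torsor under $N\cap G_\cO$.
\end{proof}

Now let $V=\bigoplus_\lambda V_\lambda$ be any isocrystal, with its slope decomposition. Iterating (i) gives $Y(V)\cong\prod_\lambda Y(V_\lambda)$. Define $Y_\cO$ as the preimage of $\prod_\lambda Y_\cO(V_\lambda)$, and put $X_\cO=X(V)\cap Y_\cO$ and $G_\cO=\prod_\lambda G(V_\lambda)_\cO$. A scalar $t$ acts by $(v',\bar v)\mapsto(\sigma^{m''}(t)v',t\bar v)$, so $Y_\cO$ is stable under $\bW^\times$.

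Thus \eqref{eq:dec} holds for all $V$, and $X(V)$ is a disjoint union of affine schemes. The central subgroup $Z=K^\times\subseteq G$ acts by scalars, and $L^\times=ZU_L$. Hence the $\theta$-part of the homology of $X(b)$ is
\begin{equation}\label{eq:def}
H_i(X(b))_\theta=\cInd_{ZG_\cO}^{G_b}H_i(X_\cO)_\theta,
\end{equation}
with $Z$ acting through $\theta$. For basic $b$ this is the definition of \cite[\S3.6]{CI23}: in terms of the truncations $X_h$ used there, $H_i(X_\cO)_\theta=H_c^{2\dim X_h-i}(X_h)_\theta$ whenever $\theta$ is trivial on $U_L^h$.

For $V$ of any dimension $m$, define the $G_\cO$-representation
\[
\cH_i(V)=H_i(Y_\cO,\delta^*\cL).
\]

\begin{lm}\label{lm:compare}
If $d\nmid m$, then $\cH_i(V)=0$ for all $i$. If $d\mid m$, then $\cH_i(V)\cong H_i(X_\cO)_{\theta_m}\oplus H_{i-1}(X_\cO)_{\theta_m}$.
\end{lm}

\begin{proof}
The map $X_\cO\times\bW^\times\to Y_\cO$, $(v,t)\mapsto tv$, is the pullback along $\delta$ of the Lang torsor for $\sigma^m$. On it, $\delta^*\cL$ becomes the pullback of $(\sigma^m)^*\cL\otimes\cL^{-1}$ from the second factor. If $d\nmid m$, we conclude by (H2) and (H3). If $d\mid m$, then $\cH_i(V)$ is the $\theta_m$-eigenspace in $H_i(X_\cO\times\bW^\times)$. The homology of $\bW^\times$ is that of $\mathbb G_m$, and translations act trivially on it.
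\end{proof}

For isoclinic $V$, the local system $\delta^*\cL$ comes from an open subset of some $V_{\ge0}/V_{>r}$. So $\bigoplus_i\cH_i(V)$ is finite-dimensional by (H1). By the next corollary this holds for all $V$. For an admissible representation $\pi$ of $G(V)$ put
\[
\hh(\pi)=\sum_i\dim\Hom_{G_\cO}(\cH_i(V),\pi)\,x^i.
\]
We write $\pi'\times\pi''$ for parabolic induction.

\begin{cor}\label{cor:product}
We have $\cH_*(V)\cong\boxtimes_\lambda\cH_*(V_\lambda)$ as graded representations. In the situation of Proposition \ref{prop:factor}(ii), we have $\hh(\pi'\times\pi'')=\hh(\pi')\hh(\pi'')$.
\end{cor}

\begin{proof}
As $\cL$ is multiplicative, the first claim follows from Proposition \ref{prop:factor}(i) and the K\"unneth formula. In the same way, (ii) and (H2) give $\cH_*(V)^{N\cap G_\cO}\cong\cH_*(V')\boxtimes\cH_*(V'')$. The second claim follows by Frobenius reciprocity, since $G=PG_\cO$ and $P\cap G_\cO$ maps onto $G(V')_\cO\times G(V'')_\cO$.
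\end{proof}

\section{Reduction to depth zero}\label{sec:depth}

In this section $V$ is isoclinic of dimension $n$ and slope $\lambda$. We take $\phi=\dot w\sigma$, and the valuation for which the $\be_i$ are orthogonal with $\|\be_i\|=i\lambda$. We embed $L^\times$ in $G$ by $t\be_i=\sigma^i(t)\be_i$. For a linear map $A$ put $F(A)=\phi A\phi^{-1}$. Let $G_{\ge a}$ and $G_{>a}$ be the congruence subgroups defined by $\|g-1\|$.

Let $g_v$ be the linear map $\be_i\mapsto\phi^iv$. Then $\Delta(v)=\det g_v$, and $v\in Y_\cO$ if and only if $g_v$ is an isometry. On $X_\cO$ the function $\Delta$ has values in $U_K$, and $\Delta(gtv)=\Nrd(g)\N_{L/K}(t)\Delta(v)$ for $g\in G_\cO$ and a scalar $t\in U_L$. For a character $\xi$ of $K^\times$, multiplication by the locally constant function $\xi^{-1}\circ\Delta$ therefore gives
\begin{equation}\label{eq:twist}
H_i(X_\cO)_{\theta\cdot(\xi\circ\N)}\cong H_i(X_\cO)_\theta\otimes(\xi\circ\Nrd).
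\end{equation}

\subsection{One step of the Howe factorization}
Assume that $\theta$ is trivial on $U_L^{r+1}$, where $r\ge1$, and that $\theta|_{U_L^r}$ has exactly $e>1$ conjugates. For $j\in\bZ/e\bZ$ let $V^j$ be the span of the $\be_i$ with $i\equiv j$. Put $V'=V^0$ and $V^\perp=\bigoplus_{j\ne0}V^j$. Then $(V',\phi^e)$ is an isocrystal relative to the base field $K_e$, and we mark the objects attached to it by a prime. The group $G'$ is the centralizer of $K_e$ in $G$. We have $Y'_\cO=Y_\cO\cap V'$, and $\delta$ restricts to $\delta'$.

We extend linear maps $V'\to V$ by zero on $V^\perp$, and put
\[
\mathfrak a=\Hom(V',V')_{\ge r}\oplus\Hom(V',V^\perp)_{\ge r/2},\qquad\mathfrak a^+=\mathfrak a_{>r/2},\qquad\mathfrak a^\perp=\Hom(V',V^\perp)_{>r/2}.
\]
For $A\in\mathfrak a$ let $\tilde A=\sum_{l=0}^{e-1}F^l(A)$. This is the unique extension of $A|_{V'}$ which commutes with $\phi$ on $V^0,\dots,V^{e-2}$. Let $J$, $J^+$, $J^\perp$ be the sets of all $1+\tilde A$ with $F^e(A)=A$ and $A$ in $\mathfrak a$, $\mathfrak a^+$, $\mathfrak a^\perp$ respectively. Then $J$ and $J^+=G'_{\ge r}J^\perp$ are subgroups of $G_\cO$ normalized by $G'_\cO$.

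\begin{prop}\label{prop:step}
There is a representation $\eta$ of $G'_\cO\ltimes J$ of dimension $[J:J^+]^{1/2}$, on which $G'_{>0}\subseteq G'_\cO$ and $J^\perp\subseteq J$ act trivially, such that each $\eta\otimes H_i(X'_\cO)_\theta$ factors through $G'_\cO J$, and
\[
H_i(X_\cO)_\theta\cong\Ind_{G'_\cO J}^{G_\cO}\bigl(\eta\otimes H_{i-s'}(X'_\cO)_\theta\bigr),\qquad s'=r(n-n/e)+\rk G-\rk G'.
\]
\end{prop}

\begin{proof}
Let $\cL_\psi$ be the Artin--Schreier sheaf of a non-trivial character of $\FF_q$. Write $\cL_\psi(f)$ for its pullback along a function $f$, so that $\cL_\psi(f^q)\cong\cL_\psi(f)$. The sheaf $\cL$ lives on $(\bW/\varpi^{r+1})^\times$. Its restriction to the subgroup of elements $1+\varpi^r[z]$ is $\cL_\psi(\beta z)$, where $\FF_q(\beta)=\FF_{q^e}$.

For $v\in Y_\cO$ and $u\in V_{>0}$, let $B_{v,u}$ be the linear map with $\phi^iv\mapsto\phi^iu$ for $0\le i<n$. Then $\|B_{v,u}\|\ge\|u\|$ and
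\begin{equation}\label{eq:perturb}
\Delta(v+u)=\Delta(v)\det(1+B_{v,u}).
\end{equation}
So $\cF=\delta^*\cL$ descends to the image $Y_r$ of $Y_\cO$ in $V_{\ge0}/V_{>r}$, and $\cH_i(V)=H_i(Y_r,\cF)$. A subscript $r$ will always denote the image in this quotient.

\smallskip\noindent\emph{Step 1: the critical locus.}
Write $P_v=\sum_k a_k\phi^{n-k}$ and $\mu_k=\val(a_k)-k\lambda\ge0$. Let $Y^\flat\subseteq Y_\cO$ be the closed subscheme on which $\mu_k\ge r/2$ for all $k$ not divisible by $e$.

Let $\mathbb K$ be the group of isometries of $V$ which preserve each $V^j$ up to terms of valuation $\ge r/2$. It is connected and $F$-stable, and $\mathbb K^F=G'_\cO J$. The map $g_v^{-1}F(g_v)$ fixes $\be_1,\dots,\be_{n-1}$ and sends $\be_0$ to $\varpi^{-\kappa}\sum_{k\ge1}a_k\be_{n-k}$. The $k$-th term of this sum has valuation $\mu_k$. So $v\in Y^\flat$ if and only if $g_v^{-1}F(g_v)\in\mathbb K$. By Lang's theorem this means $g_v\in G_\cO\mathbb K$. Hence
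\[
Y^\flat=\coprod_{g\in G_\cO/G'_\cO J}gY'',\qquad Y''=\{v:g_v\in\mathbb K\}=Y'_\cO+V^\perp_{\ge r/2}.
\]
In particular $Y^\flat$ is a union of cosets of $V_{>r/2}$.

\smallskip\noindent\emph{Step 2: localization.}
Let $v\notin Y^\flat$. For $u\in V_{>r/2}$ we have $\det(1+B_{v,u})\equiv1+\tr B_{v,u}$ modulo $\varpi^{r+1}$, and this is a homomorphism in $u$. So $\cF$ restricts to a multiplicative local system on the coset of $v$. We show that it is non-trivial.

Among the indices not divisible by $e$, let $j$ be the smallest one at which $\mu_j$ is minimal. Then $\mu_j<r/2$. Let $c_i$ be the coefficient of $\phi^iv$ in $\phi^{i+j}v$. It vanishes if $i+j<n$. If $i+j\ge n$, repeated use of $P_vv=0$ writes $c_i$ as $-\sigma^{i+j-n}(a_j)$ plus a signed sum of products of conjugates of $a_{k_1},\dots,a_{k_t}$, with $t\ge2$ and $k_1+\dots+k_t=j$. In each product some index is smaller than $j$ and not divisible by $e$. So each product has valuation greater than $\val(a_j)$.

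For $z\in\mathbb A^1$ take $u=[z]\,\varpi^r\sigma^{j-n}(a_j)^{-1}\phi^jv$. Then $\|u\|\ge r-\mu_j>r/2$, and
\[
\tr B_{v,u}\equiv-\varpi^r\sum_{i=n-j}^{n-1}[z^{q^i}]\pmod{\varpi^{r+1}}.
\]
By \eqref{eq:delta}, $\cF$ pulls back to $\cL_\psi(\beta(z^{q^{n-j}}-z^{q^n}))$ on $\mathbb A^1$. This is non-trivial because $e\nmid j$. Now (H3) and (H4) give
\begin{equation}\label{eq:local}
\cH_i(V)\cong\Ind_{G'_\cO J}^{G_\cO}H_{i-2c}(Y''_r,\cF),\qquad c=\dim V^\perp_{\ge0}/V^\perp_{\ge r/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the representation $\eta$.}
Put $\cA=\mathfrak a/\mathfrak a_{>r}$ and $\bar\cA=\mathfrak a/\mathfrak a^+=\gr_{r/2}\Hom(V',V^\perp)$. The latter is a vector space, possibly zero. The group $G'_\cO\ltimes J$ acts on $\cA$: the first factor acts on $1+\tilde A$ by conjugation, and the second by left multiplication.

Define $f\colon\cA\to\mathbb A^1$ by $\det(1+\tilde A)\equiv1+\varpi^r[f(A)]$ modulo $\varpi^{r+1}$. The function $f^q-f$ is invariant, so $\cQ=\cL_\psi(\beta(f^q-f))$ is equivariant. Only the first two coefficients of the characteristic polynomial of $\tilde A$ contribute to $f$. Writing $\langle B,B'\rangle$ for the residue of $\varpi^{-r}\tr(BB')$, we get
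\[
f(A+A')=f(A)+f(A')-\langle\tilde A,\tilde A'\rangle.
\]
The last term depends only on the classes of $A$ and $A'$ in $\bar\cA$. On $\mathfrak a^+$ we have $f^q-f=z^{q^e}-z$, where $z$ is the residue of $\varpi^{-r}\tr A$. So $\cQ$ is the pullback of a local system $\bar\cQ$ on $\bar\cA$.

The translate of $\bar\cQ$ by $A$ is $\bar\cQ\otimes\cB_A$, where $\cB_A=\cL_\psi((\beta-\beta^{1/q})\langle\tilde A,\tilde A'\rangle)$ and $A'$ is the variable. We have $\langle\tilde A,\tilde A'\rangle=\sum_{l=0}^{e-1}\langle F^{-l}\tilde A,A'\rangle^{q^l}$. On $V^j$, for $0<j<e$, the map $F^{-l}\tilde A$ equals $F^jA$ if $l<e-j$, and $F^{j-e}A$ otherwise. Removing the Frobenius twists and summing the two telescoping sums gives
\begin{equation}\label{eq:polar}
\cB_A\cong\cL_\psi\Bigl(\sum_{j=1}^{e-1}(\beta-\beta^{q^j})\,\bigl\langle F^{j-e}(F^eA-A),A'\bigr\rangle\Bigr).
\end{equation}
The argument is linear in $A'$, the factors $\beta-\beta^{q^j}$ are non-zero, and the trace pairing is perfect. So $\cB_A$ is trivial if and only if $A$ lies in the finite group $\bar\cA^{F^e}\cong J/J^+$.

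Substitute $(A+A',A')$ for the coordinates of $\bar\cA\times\bar\cA$ and integrate first over $A'$. This shows that $H_c^*(\bar\cA,\bar\cQ)\otimes H_c^*(\bar\cA,\bar\cQ^{-1})$ lies in degree $2\dim\bar\cA$ and has dimension $[J:J^+]$. Both factors vanish below degree $\dim\bar\cA$, as $\bar\cA$ is smooth and affine. So both lie in that degree. They have the same dimension, by Poincar\'e duality and the equality of Euler characteristics with and without supports \cite{Lau}. Thus $H_*(\cA,\cQ)$ is a representation $\eta$ of dimension $[J:J^+]^{1/2}$, placed in degree $\dim\bar\cA$.

The function $f$ factors through the quotient of $\cA$ by the image of $\mathfrak a^\perp$. Both $G'_{>0}$ and $J^\perp$ act trivially on this quotient, and hence on $\eta$.

\smallskip\noindent\emph{Step 4: an isotropic subspace.}
Put $W=V'_{\ge r}\oplus V^\perp_{\ge r/2}$. For $v\in Y'_\cO$ and $u\in W$ we have $B_{v,u}=\tilde A_{v,u}$ with $A_{v,u}\in\mathfrak a$. Let $\cC_v\subseteq\bar\cA$ be the subgroup of classes of the $A_{v,u}$. Let $\cN_v\subseteq\bar\cA$ be the subspace of classes of those $A'$ for which
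\[
A'\phi^kv\in\langle\phi^iv:0\le i<k\rangle\qquad(k=0,e,\dots,n-e).
\]
For such $A'$ the map $\tilde A'$ is strictly triangular in the basis $(\phi^iv)$, so $\bar\cQ$ is trivial on $\cN_v$. Evaluation at $v$ shows that $\cC_v\cap\cN_v=0$.

Let $S$ be the set of $0<j<n$ with $e\nmid j$ and $j\lambda\in r/2+\bZ$. It is stable under $j\mapsto n-j$. Counting matrix entries gives
\[
\dim\cC_v=|S|,\qquad\dim\bar\cA=\tfrac ne|S|,\qquad\dim\cN_v=\sum_{j\in S}\lfloor(n-j)/e\rfloor.
\]
Since $\lfloor j/e\rfloor+\lfloor(n-j)/e\rfloor=n/e-1$ for $j\in S$, it follows that
\begin{equation}\label{eq:dims}
\dim\bar\cA=\dim\cC_v+2\dim\cN_v.
\end{equation}

Let $\cN_v^\perp$ be the group of $A\in\bar\cA$ such that $\cB_A$ is trivial on $\cN_v$. We claim that $\cN_v^\perp=\cC_v\oplus\cN_v$. It contains $\cN_v$, because $\bar\cQ$ is trivial there. If $A=A_{v,u}$, then $F^eA-A$ kills $\phi^kv$ for $k=e,\dots,n-e$. So $F^{j-e}(F^eA-A)$ kills $\phi^iv$ for all $i<n-e$. The span of these vectors contains the image of every $A'$ as above, so $\cC_v\subseteq\cN_v^\perp$ by \eqref{eq:polar}.

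Again by \eqref{eq:polar}, $\cN_v^\perp$ is the preimage under the Lang isogeny $F^e-1$ of a linear subspace of codimension $\dim\cN_v$. By \eqref{eq:dims} its identity component is $\cC_v\oplus\cN_v$. It is generated by this component and $\bar\cA^{F^e}$. Every element of $\bar\cA^{F^e}$ lifts to an $A$ such that $\tilde A$ commutes with $\phi$, and then $A=A_{v,Av}$. So $\bar\cA^{F^e}\subseteq\cC_v$, and the claim follows.

\smallskip\noindent\emph{Step 5: separation of variables.}
Let $\Sigma\subseteq Y'_r\times\cA$ be the set of $(v,A)$ such that the class of $A$ lies in $\cC_v\oplus\cN_v$. It is closed, smooth and stable under $G'_\cO\ltimes J$, where $J$ acts trivially on $Y'_r$. Its codimension is $\dim\cN_v$. By Step 4 and (H3), the sheaf $\cF'\boxtimes\cQ$ has no compactly supported cohomology on the complement. Hence (H4) and \eqref{eq:dims} give
\[
H_i(\Sigma,\cF'\boxtimes\cQ)\cong\eta\otimes\cH_{i-|S|}(V').
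\]

Consider the maps
\[
\Sigma\longrightarrow Y'_r\times W_r\longrightarrow Y''_r,\qquad(v,A)\mapsto(v,Av),\quad(v,u)\mapsto v+u.
\]
Both are bundles of affine spaces; for the first, use matrix entries in the basis $(\phi^iv)$. They are equivariant if $g\in J$ acts in the middle by $u\mapsto g(v+u)-v$. The first has the equivariant section $(v,u)\mapsto(v,A_{v,u})$, and $\cF'\boxtimes\cQ$ is trivial on its fibers by Step 4. So $\cF'\boxtimes\cQ$ is the pullback of its restriction to the section. The isomorphism is unique if we require it to be the identity on the section, and is therefore equivariant. By \eqref{eq:delta} and \eqref{eq:perturb}, the restriction to the section is the pullback of $\cF$ from $Y''_r$. Thus $H_i(\Sigma,\cF'\boxtimes\cQ)\cong H_i(Y''_r,\cF)$ by (H1).

Together with \eqref{eq:local} we obtain $\cH_i(V)\cong\Ind(\eta\otimes\cH_{i-2c-|S|}(V'))$. The spaces $\gr_aV^\perp$ and $\gr_{r-a}V^\perp$ have the same dimension, and $|S|=\dim\gr_{r/2}V^\perp$. Therefore
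\[
2c+|S|=\dim V^\perp_{\ge0}/V^\perp_{>r}=r\dim V^\perp+\dim\gr_0V^\perp=s'.
\]
The proposition now follows from Lemma \ref{lm:compare} by induction on $i$, as all representations involved are finite-dimensional and semisimple.
\end{proof}

\subsection{Iteration}\label{sec:iteration}
Let $\theta$ be arbitrary, and choose a Howe factorization
\[
\theta=\theta^\circ\prod_{j=0}^t\xi_j\circ\N_{L/E_j},\qquad K=E_0\subsetneq\dots\subsetneq E_t\subseteq L.
\]
Here $\theta^\circ$ is trivial on $U_L^1$, and there are integers $r_1>\dots>r_t>0$ such that, for $j\ge1$, the character $\xi_j$ is trivial on $U_{E_j}^{r_j+1}$ and its restriction to $U_{E_j}^{r_j}$ has trivial stabilizer in $\Gal(E_j/E_{j-1})$. The case $t=0$ occurs exactly when $\theta|_{U_L^1}$ is Galois invariant.

Let $G^{(j)}$ be the centralizer of $E_j$, with reduced norm $\Nrd_j$. Let $J_j,J_j^+,J_j^\perp$ be the sets attached above to $G^{(j)}\subseteq G^{(j-1)}$ and $r_j$. Put
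\[
J^0=G^{(t)}_\cO J_t\cdots J_1,\qquad J^1=G^{(t)}_{>0}J_t\cdots J_1,\qquad H^1=G^{(t)}_{>0}J_t^+\cdots J_1^+=G^{(t)}_{>0}J_t^\perp\cdots J_1^\perp.
\]
Then $J^0/J^1\cong\GL_{\bar n}(\FF_Q)$, where $\bar n=\rk G^{(t)}$ and $Q^{\bar n}=q^n$. Let $\bar X$ be the classical Deligne--Lusztig variety of Coxeter type for this group. It is affine of dimension $\bar n-1$. Finally, put
\[
s=\sw(\theta)+\rk G-1.
\]

\begin{cor}\label{cor:depth}
There is a representation $\Lambda$ of $J^0$ of dimension $[J^1:H^1]^{1/2}$ such that
\[
H_i(X_\cO)_\theta\cong\Ind_{J^0}^{G_\cO}\bigl(\Lambda\otimes H_{i-s+\bar n-1}(\bar X)_{\theta^\circ}\bigr).
\]
The group $H^1$ acts on $\Lambda$ by the character $\vartheta$ which equals $\prod_{i\le t}\xi_i\circ\Nrd_i$ on $G^{(t)}_{>0}$ and $\prod_{i<j}\xi_i\circ\Nrd_i$ on $J_j^\perp$. If $t=0$, then $\Lambda=\xi_0\circ\Nrd$. Moreover,
\begin{equation}\label{eq:sign}
(-1)^s\sum_i(-1)^i\dim H_i(X_\cO)_\theta>0.
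\end{equation}
\end{cor}

\begin{proof}
Apply \eqref{eq:twist} and Proposition \ref{prop:step} alternately. The shifts add up to $\sw(\theta)+\rk G-\bar n$. One arrives at the character $\theta^\circ$ over the base field $E_t$, for which the homology is that of the first truncation $\bar X$ \cite[\S3.6]{CI23}. The virtual dimension of $H_*(\bar X)_{\theta^\circ}$ is non-zero and has sign $(-1)^{\bar n-1}$ \cite[Theorem 7.1]{DL}.
\end{proof}

\section{Background from representation theory}\label{sec:review}

We keep the notation of Section \ref{sec:depth}, so $G$ is an inner form of $\GL_n(K)$.

\subsection{Discrete series}
We use three known facts about the correspondences.
\begin{itemize}
\item[(R1)] A discrete series $\pi$ of $G$ which is not supercuspidal is a subquotient of $\pi'\times\pi''$, for discrete series $\pi',\pi''$ of smaller groups with $\cI(\pi)\cong\cI(\pi')\oplus\cI(\pi'')$ \cite{Zel,DKV,Tad,Bad}.
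\item[(R2)] On regular elliptic elements, the characters of $\pi$ and ${\rm JL}^{-1}(\pi)$ agree up to a constant sign \cite{DKV,Bad}.
\item[(R3)] Let $\theta$ be trivial on $U_L^1$, and suppose that its Deligne--Lusztig character for $G_\cO/G_{>0}$ is irreducible cuspidal up to sign. If an irreducible $\pi$ contains its inflation, then $\cI(\pi)\cong\cI_\theta$. This is part of the explicit description of both correspondences in level zero \cite{SZ,BH}.
\end{itemize}
An irreducible representation of $\mathcal W_K$ whose restriction to inertia contains $\theta|_{U_L}$ is induced from a character of $K_d^\times$ extending $\theta_d$. Hence the discrete series $\pi$ of $G$ with $\cI(\pi)\cong\cI_\theta$ form a single orbit $\mathcal D_\theta$ under unramified twisting.

\subsection{Simple types}
The data of \S\ref{sec:iteration} are those of a maximal simple character, for every $p$. To see this, twist so that $\xi_0=1$, and let $t\ge1$. Fix a character $\Psi$ of $K$ which is trivial on $\varpi\cO_K$ but not on $\cO_K$. Choose $c_j\in E_j$ with $\xi_j(1+z)=\Psi(\tr_{E_j/K}(c_jz))$ for $\val(z)>r_j/2$.

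Then $c_j$ is minimal over $E_{j-1}$ and generates $E_j$. So $c_1+\dots+c_t$ defines a simple stratum, and its partial sums form a defining sequence (cf.\ \cite[2.2.8]{BK}). The character $\vartheta$ is the product over $j$ of the characters which equal $\xi_j\circ\Nrd_j$ on $H^1\cap G^{(j)}$ and $1+A\mapsto\Psi(\tr(c_jA))$ on $H^1\cap G_{>r_j/2}$. Thus $H^1\subseteq J^1\subseteq J^0$ and $\vartheta$ satisfy the inductive definitions of \cite[\S3.3, Proposition 3.47]{Sec1}. These are recalled, without any condition on $p$, in \cite[\S2]{MY}.

By its dimension, $\Lambda$ extends the Heisenberg representation of $\vartheta$. So it is a $\beta$-extension twisted by a character of $\GL_{\bar n}(\FF_Q)$. This character factors through the determinant, because $Q\ge4$ when $t\ge1$. The following results therefore apply to every irreducible representation $\rho$ of $J^0/J^1$. They include the level zero case $t=0$.
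\begin{itemize}
\item[(T1)] If an irreducible supercuspidal representation of $G$ contains $\Lambda\otimes\rho$, then $\rho$ is cuspidal \cite[Lemme 5.3]{MS}.
\item[(T2)] Let $\rho$ be cuspidal. The elements intertwining $\Lambda\otimes\rho$ form a group $\tilde J$ normalizing $J^0$, with $\tilde J/J^0\cong\bZ$. The representation extends to $\tilde J$, and its extensions compactly induce to pairwise non-isomorphic irreducible supercuspidal representations, which are unramified twists of each other. If $G$ is split, then $\tilde J=E_t^\times J^0=ZJ^0$. See \cite[\S6.2]{BK} and \cite[Th\'eor\`eme 5.2]{Sec3}.
\end{itemize}

\subsection{Traces on very regular elements}
An element of $U_L$ is \emph{very regular} if its residue generates $\FF_{q^n}$ over $\FF_q$. Put $S_\theta=\sum_{\gamma\in\Gal(L/K)}\theta^\gamma$, and write $\Theta_\pi$ for the character of $\pi$. The following identities hold on very regular elements.
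\begin{itemize}
\item[(V1)] For $\chi$ in general position and $G=\GL_n(K)$, we have $\Theta_{\pi_\chi}=\pm S_\chi$ with a constant sign \cite{Hen}; see also \cite[\S10]{CI21}.
\item[(V2)] The trace of $\sum_i(-1)^iH_i(X(b))_\theta$ is $\pm S_\theta$ with a constant sign \cite[Proposition 7.4]{CI23}.
\end{itemize}
The next lemma is a version of Henniart's counting argument \cite{Hen}. Its hypothesis removes the small exceptional cases.

\begin{lm}\label{lm:separate}
Suppose that $\theta|_{U_L^1}$ is not Galois invariant. Let $\chi$ be a character of $U_L$ and let $c\in\mathbb C$. If $S_\theta=cS_\chi$ on very regular elements, then $c\ne0$ and $\chi$ is conjugate to $\theta|_{U_L}$.
\end{lm}

\begin{proof}
The stabilizer of $\theta|_{U_L^1}$ has order $k$, a proper divisor of $n$. The very regular set is stable under $U_L^1$. Taking the $\theta|_{U_L^1}$-isotypic part of the identity shows that the function
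\[
\sum_{\theta^\gamma=\theta\text{ on }U_L^1}\theta^\gamma\;-\;c\sum_{\chi^\gamma=\theta\text{ on }U_L^1}\chi^\gamma
\]
on the Teichm\"uller units $\FF_{q^n}^\times$ is supported on the set $B$ of elements of proper subfields. It involves at most $2k$ characters. By linear independence of characters, it suffices to show that it is zero.

For a non-zero function on a finite abelian group, the size of its support times the size of the support of its Fourier transform is at least the order of the group. So it suffices to check that $2k|B|<q^n-1$.
\begin{itemize}
\item If $n$ is prime, then $2k|B|=2(q-1)$.
\item If $n=4$, then $2k|B|\le4(q^2-1)$.
\item If $n=6$, then $2k|B|\le6(q^3+q^2-q-1)$. This is $54$ for $q=2$, and less than $8q^3$ for $q\ge3$.
\item If $n\ge8$, then $2n\le q^{n/2}$, and $2k|B|\le n(2q^{n/2}-2)\le q^n-2n$.
\end{itemize}
The inequality holds in each case.
\end{proof}

\section{Realization of ${\rm LL}$ and ${\rm JL}$ in the homology of $X(b)$}\label{sec:realization}

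For an admissible representation $\pi$ of $G_b$ put
\[
\mm_\theta(\pi)=\sum_i\dim\Hom_{G_\cO}(H_i(X_\cO)_\theta,\pi)\,x^i.
\]
This polynomial is additive in exact sequences and unchanged by unramified twists. It depends only on $\theta|_{U_L}$, and $\hh(\pi)=(1+x)\mm_\theta(\pi)$ by Lemma \ref{lm:compare}. If $Z$ acts on $\pi$ through $\theta$, then by \eqref{eq:def} it is the polynomial in Theorem A.

\subsection{Discrete series}
In this subsection $b$ is basic, $G=G_b$, and $s=\sw(\theta)+\rk G-1$.

\begin{thm}\label{thm:ds}
Let $\pi$ be a discrete series of $G$. Then $\mm_\theta(\pi)=x^s$ if $\pi\in\mathcal D_\theta$, and $\mm_\theta(\pi)=0$ otherwise.
\end{thm}

We need two lemmas.

\begin{lm}\label{lm:cusp}
Let $\pi$ be irreducible supercuspidal with $\mm_\theta(\pi)\ne0$. Then $\mm_\theta(\pi)=x^s$, and $H_i(X(b))_\theta=0$ for $i\ne s$. The representation $H_s(X(b))_\theta$ is a finite sum of pairwise non-isomorphic unramified twists of $\pi$. It is irreducible if $G$ is split.
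\end{lm}

\begin{proof}
By Corollary \ref{cor:depth}, $\pi$ contains $\Lambda\otimes\rho$ for an irreducible constituent $\rho$ of some $H_i(\bar X)_{\theta^\circ}$. By (T1), $\rho$ is cuspidal. Every cuspidal representation of $\GL_{\bar n}(\FF_Q)$ comes from a character of $\FF_{q^n}^\times$ with trivial stabilizer in $\Gal(\FF_{q^n}/\FF_Q)$. By the disjointness theorem \cite[Theorem 6.2]{DL}, which applies to the individual cohomology groups, $\theta^\circ$ is such a character. So $H_*(\bar X)_{\theta^\circ}$ is $\rho$, placed in degree $\bar n-1$ \cite[Corollary 9.9]{DL}. Thus the homology of $X(b)$ is $\cInd_{ZJ^0}^G(\Lambda\otimes\rho)$, placed in degree $s$. All claims now follow from (T2).
\end{proof}

\begin{lm}\label{lm:inversion}
Let $b=1$, let $\pi$ be an irreducible representation of $\GL_n(K)$, and let $t\in U_L$ be very regular. For all large $h$,
\[
\Theta_\pi(t)=\sum_\chi\mm_\chi(\pi)|_{x=-1}\cdot\chi(t),
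\]
where $\chi$ runs through the characters of $T_h=U_L/U_L^h$.
\end{lm}

\begin{proof}
Let $G_h=\GL_n(\cO_K/\varpi^h)$, and let $X_h$ be the reduction of $X_\cO$ modulo $\varpi^h$. We use the model of Section \ref{sec:depth}, and write $\iota\colon T_h\to G_h$ for the embedding fixed there. Put $R_\chi=\sum_i(-1)^iH_i(X_h)_\chi$. For $g\in G_h$, the sum $\sum_\chi\chi(t)^{-1}\tr(g,R_\chi)$ is the Lefschetz number of $v\mapsto t^{-1}gv$ on $X_h$.

By \cite[Theorem 3.2]{DL} it can be computed on the locus where $g_0v=t_0v$, with $g_0,t_0$ the prime-to-$p$ parts of $g,t$. Suppose that this locus contains a point $v$. Then $g_0=g_v\iota(t_0)g_v^{-1}$. The centralizer of $\iota(t_0)$ is the connected group of diagonal matrices. By Lang's theorem we may therefore conjugate in $G_h$ so that $g_0=\iota(t_0)$ and $g=\iota(t')$. The locus is then the finite set $T_h\be_0$, on which our map is multiplication by $t'/t$.

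Hence the Lefschetz number is $|T_h|$ if $g$ is conjugate to $\iota(t)$, and zero otherwise. Note that $|T_h|$ is the order of the centralizer of $\iota(t)$. Let $\pi_h$ be the space of invariants of the $h$-th congruence subgroup in $\pi$. Taking the inner product with its character gives $\tr(t,\pi_h)=\sum_\chi\langle R_\chi,\pi_h\rangle\chi(t)$. The left side equals $\Theta_\pi(t)$ for large $h$, since $\Theta_\pi$ is constant near $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ds}]
We use induction on $n$, and for each $n$ we treat the split group first. The case $n=1$ is class field theory.

\smallskip\noindent\emph{Step 1: a supercuspidal $\pi$ with $\mm_\theta(\pi)\ne0$ lies in $\mathcal D_\theta$.}
If $\theta|_{U_L^1}$ is Galois invariant, this follows from the proof of Lemma \ref{lm:cusp} and from (R3), after twisting by $\xi_0$. Assume that it is not. By Lemma \ref{lm:cusp} and (V2), $\Theta_\pi$ is a non-zero multiple of $S_\theta$ on very regular elements.

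Let $G$ be split. Then $\pi$ is compactly induced from $ZG_\cO$. So it is invariant under twisting by an unramified character of order $n$, and hence $\pi=\pi_\chi$ for some $\chi$ in general position. By (V1) and Lemma \ref{lm:separate}, $\chi$ is conjugate to $\theta$ on $U_L$. Thus $\cI(\pi)\cong\cI_\theta$.

Let $G$ be non-split, and put $\pi^*={\rm JL}^{-1}(\pi)$. Apply Lemma \ref{lm:inversion} and the split case of the theorem to $\pi^*$. They show that on very regular elements $\Theta_{\pi^*}$ is either zero, or equal to $cS_\chi$ for a character $\chi$ with $\cI(\pi^*)\cong\cI_\chi$. By (R2) and Lemma \ref{lm:separate}, the second case holds and $\chi$ is conjugate to $\theta|_{U_L}$.

\smallskip\noindent\emph{Step 2: an upper bound.}
Let $\pi$ be a discrete series which is not supercuspidal, and choose $\pi',\pi''$ as in (R1). Corollary \ref{cor:product}, Lemma \ref{lm:compare}, the induction hypothesis and \eqref{eq:additive} give
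\[
\hh(\pi'\times\pi'')=\begin{cases}(1+x)^2x^{s-1}&\text{if }\pi\in\mathcal D_\theta,\\0&\text{otherwise.}\end{cases}
\]
Here we use that a Frobenius-stable summand of $\cI_\theta$ is a multiple of $\cI_{\theta_d}$. So $\mm_\theta(\pi)=0$ if $\pi\notin\mathcal D_\theta$. If $\pi\in\mathcal D_\theta$, then additivity and the positivity of the coefficients give
\begin{equation}\label{eq:four}
\mm_\theta(\pi)\in\{0,\ x^{s-1},\ x^s,\ x^{s-1}+x^s\}.
\end{equation}

\smallskip\noindent\emph{Step 3: the sign.}
We may assume that $\theta$ is unitary. Let $R=\sum_i(-1)^iH_i(X_\cO)_\theta$, a virtual representation of $ZG_\cO$. Put $f(g)=\tr(g^{-1},R)$ on $ZG_\cO$, and extend $f$ by zero to $G$. Give $ZG_\cO/Z$ volume one. Then $\tr\pi(f)=\mm_\theta(\pi)|_{x=-1}$ for every admissible $\pi$ with central character $\theta|_Z$.

This trace vanishes on representations induced from proper parabolic subgroups, because $(1+x)^2$ divides $\hh(\pi')\hh(\pi'')$ by Lemma \ref{lm:compare}. By Steps 1 and 2 it also vanishes on the discrete series outside $\mathcal D_\theta$. On $\mathcal D_\theta$ the polynomial $\mm_\theta(\pi)$ does not depend on $\pi$; call it $\mm$. The Plancherel formula \cite{Wal} therefore reduces to
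\[
\dim R=f(1)=\mm(-1)\sum_\pi\deg(\pi).
\]
Here the sum is over the finitely many $\pi\in\mathcal D_\theta$ with central character $\theta|_Z$, and $\deg(\pi)>0$ is the formal degree. By \eqref{eq:sign} we get $(-1)^s\mm(-1)>0$.

In particular $\mm\ne0$. If $\mathcal D_\theta$ consists of supercuspidal representations, then $\mm=x^s$ by Lemma \ref{lm:cusp}. Otherwise \eqref{eq:four} applies, and $x^s$ is the only polynomial there with the required sign.
\end{proof}

\subsection{Proof of Theorem A}
Let $V$ be the isocrystal of $b$. The Levi subgroup is the stabilizer of a decomposition $V=V_1\oplus\dots\oplus V_k$ into isoclinic subobjects. Put $m_j=\dim V_j$. If $Z$ does not act on $\Pi$ through $\theta$, there are no non-zero maps. Otherwise we have to compute $\mm_\theta(\Pi)$. By Corollary \ref{cor:product},
\[
(1+x)\,\mm_\theta(\Pi)=\prod_{j=1}^k\hh(\tau_j).
\]
By Lemma \ref{lm:compare} and Theorem \ref{thm:ds}, the $j$-th factor vanishes unless $d\mid m_j$ and $\cI(\tau_j)\cong\cI_{\theta_{m_j}}$. In that case it equals $(1+x)\,x^{\sw(\theta_{m_j})+\rk G(V_j)-1}$. These conditions hold for all $j$ if and only if $\bigoplus_j\cI(\tau_j)\cong\cI_\theta$. The formula follows from \eqref{eq:additive} and $\sum_j\rk G(V_j)=\rk G_b$.

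If $d\nmid\dim V_\lambda$ for some slope $\lambda$, then $\cH_*(V)=0$ by Corollary \ref{cor:product} and Lemma \ref{lm:compare}. So all $H_i(X(b))_\theta$ vanish. Otherwise $G_b$ has a discrete series satisfying the two conditions of the theorem, and the formula shows that the homology is non-zero. \qed

\subsection{Proof of Corollary B}
Here $d=n$. So the homology vanishes for non-basic $b$, by the last assertion of Theorem A. Let $b$ be basic. Then $\pi_\theta$ is supercuspidal and lies in $\mathcal D_\theta$. By Theorem \ref{thm:ds} and Lemma \ref{lm:cusp}, the homology lies in degree $s$ and is a non-zero sum of pairwise non-isomorphic unramified twists of $\pi_\theta$. Each has central character $\theta|_Z$, which is also the central character $\det\sigma_\theta$ of $\pi_\theta$. So the twisting characters have order dividing $n$, and such twists fix $\pi_\theta$. \qed

\section{Deligne--Lusztig sheaves on ${\rm Isoc}_{\mathbf G}$}\label{sec:general}

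\subsection{Unramified groups}
Let $\mathbf G$ be an unramified reductive group over $K$, with a rational Borel subgroup $\mathbf B=\mathbf T\mathbf U$. Let $\alpha_1,\dots,\alpha_l$ represent the $\sigma$-orbits of simple roots, with reflections $s_i$. Let $c=s_1\cdots s_l$ be the twisted Coxeter element, and put $\beta_i=s_1\cdots s_{i-1}\alpha_i$. Let $\dot c\in\mathbf G(\breve K)$ be any lift of $c$. Following \cite{Iva23a}, put
\[
\dot X_{\dot c}(b)=\{g\in L(\mathbf G/\mathbf U):g^{-1}b\sigma(g)\in L(\mathbf U\dot c\mathbf U)\}.
\]
We assume that it is non-empty. The $\sigma$-centralizer $G_b$ acts on it, and so does $\mathbf T_c(K)$, where $\mathbf T_c$ is $\mathbf T$ with the Frobenius $c\sigma$.

Define $Y$ in the same way, by the condition $g^{-1}b\sigma(g)\in L\mathbf U\,\delta(g)\dot c\,L\mathbf U$ with $\delta(g)\in L^+\mathbf T$. As before, $\dot X_{\dot c}(b)\times L^+\mathbf T\to Y$ is the pullback along $\delta$ of the Lang torsor of $\mathbf T_c$. A smooth character $\theta$ of $\mathbf T_c(K)$ gives a multiplicative local system $\cL$ on $L^+\mathbf T$.

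We call $\theta$ \emph{non-singular} if $(\alpha^\vee)^*\cL$ is non-trivial for every root $\alpha$. Equivalently, $\theta\circ\N_{K_m/K}\circ\alpha^\vee$ is non-trivial on $U_{K_m}$, where $K_m$ splits $\mathbf T_c$. For $\GL_n$ this means general position.

We use the following known results. Let $\mathbf S=\mathbf U^-\cap c\mathbf Uc^{-1}$.
\begin{itemize}
\item[(G1)] The space $\dot X_{\dot c}(b)$ is isomorphic to $\{g\in L\mathbf G:g^{-1}b\sigma(g)\in L\mathbf S\,\dot c\}$ \cite[Proposition 3.1]{IN24}. It is thus a pro-\'etale $G_b$-torsor over the Newton stratum of $b$ in $L\mathbf S\,\dot c$ \cite[Theorem I.2.1]{FS}.
\item[(G2)] In the root coordinates of $\mathbf S$, this Newton stratum is a product of factors $\varpi^k\bW$ and $\varpi^k\bW^\times$. This is the main theorem of \cite{Nie23}.
\item[(G3)] If $b$ is basic, then $\dot X_{\dot c}(b)$ is a disjoint union of affine schemes stable under $\mathbf T_c(\cO_K)$ \cite{Iva23b,Nie23}; see \cite[\S4]{IN24}.
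\end{itemize}
By (G1) and (G2), $Y$ is a $G_b$-torsor over a product of copies of $\bW$ and $\bW^\times$. This base is irreducible and normal.

After $\sigma$-conjugation, the Newton point $\nu$ of $b$ is dominant and $b$ is a basic element of its centralizer $\mathbf M$. Then $G_b\subseteq\mathbf M(\breve K)$. Let $I$ be the set of $i$ with $\langle\alpha_i,\nu\rangle>0$. Deleting the $s_i$ with $i\in I$ from $c$ leaves a twisted Coxeter element $c_M$ of $\mathbf M$.

\begin{prop}\label{prop:general}
For a suitable lift of $c_M$, with associated space $Y^M$ for $(\mathbf M,b)$, there is a $G_b$-equivariant isomorphism $Y\cong Y^M\times(\bW^\times)^I$ under which
\[
\delta=\delta_M\cdot\prod_{i\in I}\beta_i^\vee(z_i).
\]
The projection to $Y^M$ is $L^+\mathbf T$-equivariant.
\end{prop}

\begin{proof}
Let $\bar{\mathbf P}=\mathbf M\bar{\mathbf N}$ be opposite to the standard parabolic subgroup $\mathbf M\mathbf N$. Let $Y^\circ\subseteq Y$ be the subfunctor on which $g$ lies in the open cell $\bar{\mathbf P}\mathbf U$.

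\smallskip\noindent\emph{Step 1: $Y^\circ$ and $Y$ have the same geometric points.}
This is Lusztig's argument \cite[\S2]{Lus76}. Say that $g\mathbf B$ has position $y^{-1}\nu$ if $g\in\bar{\mathbf P}y\mathbf B$ with $y$ in the Weyl group. For a geometric point $g$ of $Y$, consider the gallery of type $(s_1,\dots,s_l)$ from $g\mathbf B$ to $b\sigma(g)\mathbf B$. Its positions $\nu_0,\dots,\nu_l$ satisfy $\nu_i\in\{\nu_{i-1},s_i\nu_{i-1}\}$ and $\nu_l=\sigma\nu_0$.

The $\alpha_i^\vee$ are linearly independent in the $\sigma$-coinvariants. So all $\nu_i$ are equal, and $\sigma\nu_0=\nu_0$. If $\langle\alpha_i,\nu_0\rangle<0$, a line of type $s_i$ contains at most one point in position $\nu_0$, whereas the gallery provides two. Hence $\nu_0$ is dominant, so $\nu_0=\nu$.

\smallskip\noindent\emph{Step 2: the structure of $Y^\circ$.}
The same independence shows that for $h\in\bar{\mathbf P}\cap\mathbf Bc\mathbf B$, the gallery from $\mathbf B$ to $h\mathbf B$ stays in the open cell. Fix root homomorphisms $u_\alpha$ and the corresponding lifts $\dot s_i$. Following the gallery, we see that the variety $\bar{\mathbf P}\cap\mathbf Bc\mathbf B$ has the coordinates
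\[
h=t\,h_1\cdots h_l\,u,\qquad t\in\mathbf T,\quad u\in\mathbf U\cap\mathbf M,
\]
where $h_i=u_{\alpha_i}(y_i)\dot s_i$ for $i\notin I$, and $h_i=u_{-\alpha_i}(a_i)$ with $a_i\in\mathbb G_m$ for $i\in I$.

The Levi component of $h$ is obtained by deleting the $h_i$ with $i\in I$. The group $\mathbf U\cap\mathbf M$ commutes with these factors. So the $a_i$ are invariant under left and right multiplication by $\mathbf U\cap\mathbf M$. A computation in ${\rm SL}_2$ gives
\begin{equation}\label{eq:torus}
h\in\mathbf U\cdot t\prod_{i\in I}\beta_i^\vee(\pm a_i^{-1})\,\dot s_1\cdots\dot s_l\cdot\mathbf U.
\end{equation}

Write a point of $Y^\circ$ as $g=\bar um$, with $\bar u\in L\bar{\mathbf N}$ and $m\in L\mathbf M$, and put $h=g^{-1}b\sigma(g)$. The map $\bar u\mapsto\bar u^{-1}b\sigma(\bar u)b^{-1}$ is an automorphism of the functor $L\bar{\mathbf N}$, because $\bar{\mathbf N}$ is filtered by vector groups on which $b\sigma$ has non-zero slopes. So for fixed $m$, the element $h$ runs exactly once through the elements of $L(\bar{\mathbf P}\cap\mathbf Bc\mathbf B)$ with Levi component $m^{-1}b\sigma(m)$, subject to $\delta(g)\in L^+\mathbf T$. Such an $h$ is specified by $(a_i)_{i\in I}$.

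The valuation of the torus element in \eqref{eq:torus} is prescribed by $\dot c$. The image of $\val(t)$ in $\pi_1(\mathbf M)_\sigma$ is the Kottwitz invariant of $b$. The $\beta_i^\vee$ with $i\in I$ are linearly independent in $\pi_1(\mathbf M)_\sigma\otimes\mathbb Q$. So the $\val(a_i)$ and $\val(t)$ are constant on $Y^\circ$. Put $z_i=\pm\varpi^{\val(a_i)}a_i^{-1}$, and absorb the constants into the lift of $c_M$. Then $g\mapsto(m,(z_i))$ is an isomorphism $Y^\circ\cong Y^M\times(\bW^\times)^I$ with the required properties.

\smallskip\noindent\emph{Step 3: $Y^\circ=Y$.}
Let $\Delta(g)$ be the determinant of the block of ${\rm Ad}(g)$ on ${\rm Lie}\,\mathbf N$. This regular function is invertible exactly on the open cell, and its restriction to $\mathbf M$ is a character. By Step 1, $\val\Delta$ is finite on $Y$. We have to show that it is locally constant.

Push out the $G_b$-torsor $Y$ along $\val\Delta\colon G_b\to\bZ$. A $\bZ$-torsor over an irreducible normal scheme is trivial. So there is a locally constant function $\epsilon\colon Y\to\bZ$ such that $\val\Delta-\epsilon$ is $G_b$-invariant. This difference is locally constant on $Y^\circ$. By Step 2, and by (G1) and (G2) for $\mathbf M$, the quotient of $Y^\circ$ by $G_b$ is connected. So the difference is constant on $Y^\circ$, and hence on $Y$ by Step 1.
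\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition \ref{prop:general} and (G3) for $\mathbf M$, the space $Y$ is a disjoint union of $L^+\mathbf T$-stable affine schemes $Y_1=Y_1^M\times(\bW^\times)^I$. So $\dot X_{\dot c}(b)$ is the disjoint union of the affine schemes $X_1=Y_1\cap\delta^{-1}(1)$, and its homology is the direct sum of theirs. Consider the eigenspace of $\theta|_{\mathbf T_c(\cO_K)}$. As in Lemma \ref{lm:compare},
\[
H_*(X_1)_\theta\otimes H_*(L^+\mathbf T)\cong H_*(Y_1,\delta^*\cL)\cong H_*(Y_1^M,\delta_M^*\cL)\otimes\bigotimes_{i\in I}H_*\bigl(\bW^\times,(\beta_i^\vee)^*\cL\bigr).
\]
If $b$ is non-basic, then $I\ne\varnothing$. So the right side vanishes by (H3).
\end{proof}

\subsection{Relation to ${\rm Bun}_{\mathbf G}$}\label{sec:sheaf}
In \cite[\S9]{CI23}, the groups $H_i(\dot X_{\dot c}(b))_\theta$ are the homology groups of the stalks of a complex ${\rm DL}_{c,\theta}$ on the stack of isocrystals. Theorem C says that for non-singular $\theta$ these stalks vanish off the basic locus.

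For $\GL_n$ and $\theta$ in general position, Corollary B identifies all of them with the stalks of the Hecke eigensheaf of Ansch\"utz--Le Bras \cite{ALB}, up to a shift. The shift is $\sw(\theta)+\gcd(n,\kappa)-1$ on the component of degree $\kappa$, so it varies with the component. This is the stalk computation needed for \cite[Conjecture 9.6]{CI23}. The remaining part of that conjecture is the construction of the functors from ${\rm Isoc}_{\mathbf G}$ to ${\rm Bun}_{\mathbf G}$ used there, and their compatibility with extension from the basic locus. We do not address it.

\end{document}
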